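\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,algorithm,algorithmic,multicol}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{fact}{Fact}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\ct}{c_{\mathrm{tree}}}
\newcommand{\cl}{c_{\mathrm{line}}}

\title{Embedding General Metrics into the Line with Distortion $c^{O(1)}$,\\
and into Trees with Distortion $c^{O(1)}\log^3 n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In the minimum distortion embedding problem, the input is an $n$-point metric that embeds into the line, or into a tree, with distortion $c$. The task is to find, in polynomial time, an embedding whose distortion is not much larger. B\u{a}doiu, Indyk and Sidiropoulos \cite{BIS07} achieved distortion $(c\log n)^{O(\sqrt{\log\Delta})}$ for both targets, where $\Delta$ is the spread of the metric. We remove the dependence on $\Delta$, and obtain distortion $c^{O(1)}$ for the line and $O(c^{16}\log^3 n)$ for trees.
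\end{abstract}

\section{Introduction}
Lines and trees are the simplest shapes that one can fit to a table of distances. They are used to order data, to reconstruct phylogenies and to design networks. Neither shape fits every metric: already the $n$-cycle requires distortion $\Omega(n)$. It is therefore natural to compare the embedding that we find with the best embedding of the given input.

This paper is about the \emph{minimum distortion embedding} problem. We are given a metric space $(X,d)$ with $n$ points. A map $\varphi$ from $X$ into the line, or into a weighted tree, has distortion $\alpha$ if, after scaling,
$$\forall x,y\in X,\qquad d(x,y)\le \mathrm{distance}(\varphi(x),\varphi(y))\le\alpha\cdot d(x,y)~.$$
Let $c$ be the smallest possible distortion. Can a polynomial time algorithm find an embedding with distortion $\mathrm{poly}(c)$, or at least $\mathrm{poly}(c\log n)$?

B\u{a}doiu, Chuzhoy, Indyk and Sidiropoulos \cite{BCIS05} studied this question for the line. They obtained distortion $\Delta^{3/4}\cdot\mathrm{poly}(c)$ for general metrics, where the \emph{spread} $\Delta$ is the ratio between the largest and the smallest distance. They obtained $\mathrm{poly}(c)$ when the input is a weighted tree. They also proved that $c$ is NP-hard to approximate within $n^{\delta}$ for some constant $\delta>0$, so a bound that is nearly linear in $c$ is out of reach.

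B\u{a}doiu, Indyk and Sidiropoulos \cite{BIS07} gave the first algorithm for embedding general metrics into trees. Its distortion is $(c\log n)^{O(\sqrt{\log\Delta})}$, and it yields the same bound for the line. To the best of our knowledge these bounds have not been improved. For constant $c$ they are superpolylogarithmic when $\Delta=\mathrm{poly}(n)$, and they say nothing when $\Delta$ is exponential.

Our main contribution is a positive answer for both targets, with no assumption on the spread. For the line we find an embedding with distortion $c^{O(1)}$ (Theorem~\ref{thm:line}). For trees we find one with distortion $O(c^{16}\log^3n)$ (Theorem~\ref{thm:tree}). Both problems thus have $O(n^{1-\varepsilon})$-approximation algorithms for a constant $\varepsilon>0$, and so does the minimum dilation spanning tree problem (Corollary~\ref{cor:approx}). We did not optimize the exponents. Whether the factor $\log^3n$ can be removed for trees remains open.

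\subsection{Related Work}
Much more is known for metrics of unweighted graphs. Distortion $O(c^2)$ can be achieved for the line \cite{BDG05}, and $O(c)$ for trees \cite{BIS07,CDN12}. The problem for the line is also fixed parameter tractable in $c$ \cite{FFL13}. For general metrics, Nayyeri and Raichel \cite{NR15,NR19} gave approximation algorithms whose running time is exponential in $c$, and for trees also depends on the doubling dimension. Matou\v{s}ek and Sidiropoulos \cite{MS10} proved polynomial hardness for embeddings into $\mathbb{R}^m$, for every fixed $m\ge2$.

Eppstein \cite{Epp00} asked whether a spanning tree of minimum dilation of a planar point set can be computed or approximated efficiently. The exact problem is NP-hard \cite{CHL08}. If the tree must be a subgraph of a given unweighted graph, an $O(\log n)$-approximation is known \cite{EP08,DK14}. Our trees may join any two points, so we do not address that variant for weighted graphs.

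When distances need only be preserved in expectation, distortion $O(\log n)$ is possible for every input \cite{FRT04}, even with spanning trees of a given graph \cite{Haj26}.

Finally, in the Steiner point removal problem one looks for a minor that preserves the distances among $k$ terminals. Gupta \cite{Gup01} achieved distortion $8$ for trees. For general graphs, the bounds $O(\log^5k)$ of \cite{KKN15} and $O(\log^2k)$ of \cite{Che18} were followed by the bound $O(\log k)$ of Filtser \cite{Fil18}.

\subsection{Technical Ideas}
The algorithm of \cite{BIS07} works through groups of distance scales and loses a factor in each group. To avoid such a product of losses we use an accounting that resembles that of \cite{Fil18}. There, each vertex $v$ is treated at the scale of its distance $D(v)$ from the terminals. A path is cut into intervals of length about $D(v)/\log k$, and the detour that a cluster causes is charged to just one interval. The total loss over all rounds is then a sum of detours, each measured in the input metric.

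In our setting the algorithm chooses the terminals. In each round it adds a path of new terminals, which we call a \emph{highway}. A \emph{gauge} $\sigma(x)$, roughly the distance from $x$ to the highways built so far, plays the role of $D(v)$. Points are put in the same cluster when they are linked by steps of length at most $\sigma/(\mathrm{poly}(c)\log n)$. Each cluster is attached to the last highway by one edge, and is handled recursively. Highways are aimed at centroids, so there are $O(\log n)$ rounds. A pair $u,v$ is separated only when the gauge near it has dropped to $\mathrm{poly}(c)\log n\cdot d(u,v)$. From then on it pays for one detour per round. The $\log n$ in the step length makes the remaining multiplicative loss $1+O(1/\log n)$ per round.

The charging in \cite{Fil18} relies on exponential radii and a concentration bound. We do not use these, since a single pair of points offers nothing to average over. Instead we choose the highway so that every cluster is confined to one interval of it. A nearly shortest path need not have this property. Consider a comb with a densely sampled spine and long teeth. A path may hop along the tips of the teeth, and then the spine is a single cluster that runs beside the whole path.

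We rule this out by locating the long edges of the unknown optimal path. A long edge shows itself as a place near which \emph{every} chain of points between the two ends must take a long step, and this can be tested in polynomial time. Steps taken near such places receive a discount, and the highway is a cheapest chain. Its locally longest steps then lie next to long edges of the optimal tree. No cluster can cross these edges, so they cut the highway into the required intervals.

When the optimal tree is a path, one highway can pass close to all points of a cluster. The gauge then halves in each round, the detours form a geometric series, and no logarithm is lost.

Several ingredients are borrowed. Clustering at the scale of the distance to a set is the idea of the Whitney decomposition; see \cite{LN05}. The fact that all chains must pass near a geodesic is the bottleneck property of \cite{Man05}. Highways appear in \cite{ABN08}, centroid recursion for tree spanners in \cite{DK14}, and the reduction from the line to trees in \cite{BIS07}.

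\section{Preliminaries}
The notation is collected in Appendix~\ref{app:index}.

Let $(X,d)$ be a metric space with $n\ge2$ points. We write $\cl$ for its optimal distortion into the line, and $\ct$ for its optimal distortion into a weighted tree, which may have extra vertices. A \emph{spanning tree} of $X$ is a tree $T$ with vertex set $X$ in which each edge $xy$ has length $d(x,y)$. Its \emph{dilation} is $\max_{x\ne y}d_T(x,y)/d(x,y)$. A minimum spanning tree has dilation at most $n-1$. An embedding into the line with distortion $O(n)$ can always be found in polynomial time \cite{Mat90}. We use two further results.

\begin{fact}[\cite{Gup01}]\label{fact:gupta}
Given a weighted tree $Y$ and a set $X$ of its vertices, one can compute in polynomial time a weighted tree $T$ with vertex set $X$ such that $d_Y\le d_T\le8d_Y$ on $X$.
\end{fact}

\begin{fact}[\cite{BCIS05}]\label{fact:bcis}
Given a weighted tree whose metric embeds into the line with distortion $\alpha$, one can compute in polynomial time an embedding of it into the line with distortion $O(\alpha^{\gamma_0})$, where $\gamma_0$ is an absolute constant.
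\end{fact}

\subsection{Chains and Gauges}
A \emph{step} is a pair $(x,x')$ of distinct points of $X$, and its length is $d(x,x')$. A \emph{chain} is a sequence of points in which every two consecutive points form a step.

A \emph{gauge} is a function $\sigma:X\to\mathbb{R}_{\ge0}$ with $|\sigma(x)-\sigma(y)|\le d(x,y)$ for all $x,y$. Given a parameter $\theta$, a step $(x,x')$ is \emph{$\sigma$-fine} if
$$d(x,x')\le\theta\cdot\min\{\sigma(x),\sigma(x')\}~.$$
A chain is $\sigma$-fine if all its steps are. The \emph{$\sigma$-clusters} of a set $A\subseteq X$ are the connected components of the graph on $A$ whose edges are the $\sigma$-fine steps.

\subsection{The Reference Tree}
Our procedures receive a number $c\ge2$. We analyze them under the assumption that some tree $T^*$ with vertex set $X$, edge lengths $w$ and path metric $\rho$ satisfies
\begin{equation}\label{eq:ref}
d\le\rho\le c\cdot d~.
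\end{equation}
The procedures do not know $T^*$. By Fact~\ref{fact:gupta}, such a tree exists whenever $c\ge8\ct$. If $c\ge\cl$, we may take $T^*$ to be a path.

Let $[x,y]$ be the path from $x$ to $y$ in $T^*$. A step $(x,x')$ \emph{crosses} the vertices and edges of $[x,x']$. The next fact follows directly from \eqref{eq:ref}, and we often use it without mention.

\begin{fact}\label{fact:cross}
Every edge of $[x,y]$ is crossed by a step of every chain from $x$ to $y$. If a step has length $\lambda$, then every edge $f$ that it crosses has $w(f)\le c\lambda$, and every vertex that it crosses is within distance $c\lambda$ of both ends of the step.
\end{fact}

Distances are measured in $d$ unless we say otherwise. The distance between steps, edges and points is the least distance between their ends.

\section{Algorithm}
Set
$$B=800c^3,\qquad M=20c^2B,\qquad K=2cM~.$$
The parameter $\theta$ will always satisfy $0<\theta\le1/M$.

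\subsection{Highways}
We define the \emph{highway} $P$ from a point $a$ to a point $b$, and its gauge $\sigma_P$. If $a=b$, then $P$ consists of this point and $\sigma_P(x)=d(x,b)$. Suppose that $a\ne b$.

A step $(p,p')$ is \emph{near} $x$ if $\min\{d(x,p),d(x,p')\}\le c\cdot d(p,p')$. The \emph{gap} $r(x)$ is the largest $r$ such that every chain from $a$ to $b$ has a step near $x$ of length at least $r$. If some such chain has no step near $x$, then $r(x)=0$. Computing $r(x)$ is a bottleneck path problem, in which the steps that are not near $x$ have weight $0$.

Let $W=\{x: r(x)>0\}$. A step $(x,x')$ inside $W$ is \emph{cheap} if $d(x,x')\le c\cdot r(x)$. A cheap step costs $d(x,x')$, and any other step inside $W$ costs $3c\cdot d(x,x')$. The highway $P=(q_0,\dots,q_N)$ is a chain of minimum cost inside $W$ from $q_0=a$ to $q_N=b$.

Lay $P$ out on the real line, with $q_i$ at position $t_i=\sum_{j\le i}d(q_{j-1},q_j)$. Each step $e$ of $P$ occupies an interval, whose length we denote by $\ell(e)$. We write $\dist$ for distances between positions and such intervals. The \emph{thickness} at position $t\in[0,t_N]$ is
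\begin{equation}\label{eq:thick}
s(t)=\max_{e}\Big(\ell(e)-\frac{\dist(t,e)}{B}\Big)~.
\end{equation}
Note that $s(t)\ge\ell(e)>0$ when $t$ lies in the interval of $e$. Finally, set
$$\sigma_P(x)=\min\Big\{\,d(x,b),\ \min_i\big(d(x,q_i)+s(t_i)\big)\Big\}~.$$
In both cases $\sigma_P$ is a gauge, $\sigma_P(x)\le d(x,b)$, and some point of $P$ is within distance $\sigma_P(x)$ of $x$.

\subsection{Building the Tree}
We have two recursive procedures. Each builds a tree $Y$ whose \emph{nodes} are copies of points of $X$. The length of an edge of $Y$ is the distance between the points that it joins. A call receives a set $C$ and a gauge $\sigma$. It adds a highway to $Y$, as a path of new nodes, and the last node of this path \emph{represents} the point $b$. A highway may use copies of points outside $C$.

The first call has $C=X$ and the constant gauge $\sigma=\diam(X)/\theta$, for which all steps are fine. Hence in every call, any two points of $C$ are joined by a $\sigma$-fine chain.

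Algorithm~\ref{alg:tree} handles an arbitrary $T^*$. It uses $H=\lfloor\log_2n\rfloor+1$ and $\theta=1/(12c^3KH)$.

\begin{algorithm}[!ht]
\caption{$\texttt{Tree}(C,\sigma)$}\label{alg:tree}
\begin{algorithmic}[1]
\STATE Let $a$ minimize $\sigma$ over $C$.
\STATE Choose $b\in C$ such that every $d(\cdot,b)$-cluster of $C\setminus\{b\}$ has at most $|C|/2$ points.
\STATE Add the highway $P$ from $a$ to $b$ to $Y$, and set $\sigma'\leftarrow\min\{\sigma,\sigma_P\}$.
\FOR{every $\sigma'$-cluster $C'$ of $C\setminus\{b\}$}
\STATE Run $\texttt{Tree}(C',\sigma')$. Join the first node of its highway to the closest node of $P$.
\ENDFOR
\end{algorithmic}
\end{algorithm}

Algorithm~\ref{alg:line} handles the case where $T^*$ is a path. It uses $\theta=1/M$.

\begin{algorithm}[!ht]
\caption{$\texttt{Line}(C,\sigma)$}\label{alg:line}
\begin{algorithmic}[1]
\STATE Choose $a,b\in C$ whose highway $P$ satisfies $\sigma_P(u)\le\sigma(u)/2$ for all $u\in C$.
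\STATE Add $P$ to $Y$.
\FOR{every $\sigma_P$-cluster $C'$ of $C\setminus\{b\}$}
\STATE Run $\texttt{Line}(C',\sigma_P)$, and let $P'$ be its highway.
\STATE Let $y$ minimize $\sigma_P$ over $C'$. Join the node of $P'$ closest to $y$ and the node of $P$ closest to $y$.
\ENDFOR
\end{algorithmic}
\end{algorithm}

All choices are made by trying all candidates. A run is abandoned if a required choice does not exist. In a completed run every point is represented exactly once, so there are $n$ calls, and the running time is polynomial. By the triangle inequality, $d_Y\ge d$ on the representatives.

We then contract the edges of length $0$, remove the nodes that are not representatives by Fact~\ref{fact:gupta}, and shorten each edge $xy$ to $d(x,y)$. This gives a spanning tree $T$ of $X$ with $d\le d_T\le8d_Y$. We do all this for every power of two $c$ between $2$ and $O(n)$, and keep the tree of least dilation. For the line, we finish by applying Fact~\ref{fact:bcis} to this tree.

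\begin{theorem}\label{thm:tree}
There is a deterministic polynomial time algorithm that, given an $n$-point metric space, returns a spanning tree of it with dilation $O(\ct^{16}\log^3n)$.
\end{theorem}

\begin{theorem}\label{thm:line}
There are an absolute constant $\gamma$ and a polynomial time algorithm that, given a finite metric space, returns an embedding of it into the line with distortion $O(\cl^{\gamma})$.
\end{theorem}

\section{Highway Properties}
Fix $a$ and $b$, let $P$ be their highway, and let $\Pi=[a,b]$. The rest of the paper uses only the length bound of Lemma~\ref{lem:steps}(1), together with Lemmas~\ref{lem:confine} and~\ref{lem:thin}. These three statements are immediate when $a=b$, so we assume here that $a\ne b$.

We first show that the gaps locate the edges of $\Pi$.

\begin{lemma}\label{lem:gaps}
(1) If $p$ is an end of an edge $f$ of $\Pi$, then $r(p)\ge w(f)/c$.\\
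(2) For every $x\in W$ there is an edge $f$ of $\Pi$ with $w(f)\ge r(x)$ and $d(x,f)\le c\cdot w(f)$.
\end{lemma}
\begin{proof}
(1) Every chain from $a$ to $b$ has a step that crosses $f$. By Fact~\ref{fact:cross}, this step is near $p$ and has length at least $w(f)/c$.

(2) The vertices of $\Pi$ form a chain from $a$ to $b$. So some edge $f=pp'$ of $\Pi$ is near $x$ and has $d(p,p')\ge r(x)$. Now use $d(p,p')\le w(f)$.
\end{proof}

By part (1), $\Pi$ lies in $W$, and its edges are cheap steps in both directions. In particular, the highway exists.

\begin{lemma}\label{lem:steps}
(1) For all $i,k$ we have $|t_k-t_i|\le3c\cdot d(q_i,q_k)$.\\
(2) For every step $e$ of $P$ there is an edge $f$ of $\Pi$ with $w(f)\ge\ell(e)/(4c)$ and $d(e,f)\le c\cdot w(f)$.
\end{lemma}
\begin{proof}
(1) The length of the part of $P$ between $q_i$ and $q_k$ is at most its cost. This cost is at most that of the direct step.

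(2) Let $e=(x,x')$ and $\ell=\ell(e)$. Let $f$ and $f'$ be the edges that Lemma~\ref{lem:gaps}(2) gives for $x$ and $x'$. If $e$ is cheap, then $w(f)\ge r(x)\ge\ell/c$, and $f$ is as required.

Otherwise $e$ costs $3c\ell$. Choose ends $p$ of $f$ and $p'$ of $f'$ with $d(x,p)\le c\cdot w(f)$ and $d(x',p')\le c\cdot w(f')$, and set $\eta=d(x,p)+d(x',p')$. We could replace $e$ by going from $x$ to $p$, along $\Pi$ to $p'$, and then to $x'$. As $P$ has minimum cost,
$$3c\ell\le3c\eta+\rho(p,p')\le3c\eta+c(\ell+\eta)~.$$
Thus $\eta\ge\ell/2$, and one of $f,f'$ has length at least $\ell/(4c)$.
\end{proof}

A step of $P$ is \emph{dominant} if it attains the maximum in \eqref{eq:thick} for some $t$. Each dominant step marks an edge of $\Pi$ that no cluster can cross.

\begin{lemma}\label{lem:dominant}
Let $e$ be a dominant step of length $\ell$, and let $f$ be the edge given by Lemma~\ref{lem:steps}(2). Then:
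\begin{enumerate}
\item $\ell/(4c)\le w(f)\le4c\ell$ and $d(e,f)\le4c^2\ell$.
\item Every step $e'$ of $P$ that crosses $f$ has $\dist(e,e')\le24c^3\ell$.
\item No $\sigma_P$-fine step crosses $f$.
\end{enumerate}
\end{lemma}
\begin{proof}
Suppose that $e$ attains $s(t)$. Every step $e'$ of $P$ has $\dist(t,e')\le\dist(t,e)+\ell+\dist(e,e')$. So the maximality of $e$ gives
\begin{equation}\label{eq:dom}
\ell(e')\le2\ell+\dist(e,e')/B~.
\end{equation}

Let $e'$ be a step of $P$ that crosses $f$, and let $\ell'$ be its length. Such a step exists because $f$ lies on $\Pi$. We have $w(f)\le c\ell'$, and hence $d(e,e')\le c\cdot w(f)+c\ell'\le2c^2\ell'$. By Lemma~\ref{lem:steps}(1), $\dist(e,e')\le6c^3\ell'$. Now \eqref{eq:dom} gives $\ell'\le2\ell+\ell'/2$, that is, $\ell'\le4\ell$. Items 1 and 2 follow.

By \eqref{eq:dom}, the thickness on the interval of $e$ is at most $2\ell$. So the end $p$ of $f$ that is closest to $e$ satisfies
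$$\sigma_P(p)\le4c^2\ell+2\ell\le5c^2\ell\le20c^3w(f)~.$$
Suppose that a step $(x,x')$ of length $\lambda$ crosses $f$. Then $w(f)\le c\lambda$ and $d(x,p)\le c\lambda$. Hence $\sigma_P(x)\le21c^4\lambda<M\lambda\le\lambda/\theta$, and the step is not $\sigma_P$-fine.
\end{proof}

The next lemma confines each cluster to one interval of the highway. It says that a cluster cannot come close to the highway at two distant places.

\begin{lemma}\label{lem:confine}
If every edge of $[x,x']$ is crossed by some $\sigma_P$-fine step, then
$$\rho(x,x')\le K\cdot\max\{\sigma_P(x),\sigma_P(x')\}~.$$
In particular, this holds when $x$ and $x'$ are joined by a $\sigma_P$-fine chain.
\end{lemma}
\begin{proof}
Let $R=\max\{\sigma_P(x),\sigma_P(x')\}$. There is an index $i$ such that $d(x,q_i)\le R$, and either $s(t_i)\le R$ or $i=N$. Let $k$ be such an index for $x'$, and assume by symmetry that $i\le k$. Set $L=t_k-t_i$. If $L\le MR$, then $\rho(x,x')\le c(M+2)R\le KR$.

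Assume that $L>MR$. We will find an edge of $[x,x']$ that no $\sigma_P$-fine step crosses, which is a contradiction. Note that $i<N$, so $s(t_i)\le R$. Also $BR\le L/80$.

Let $t^*=(t_i+t_k)/2$, and let $e$ attain $s(t^*)$. Denote its interval by $[\alpha,\beta]$ and its length by $\ell$. From $s(t^*)>0$ and $s(t_i)\le R$ we get
\begin{equation}\label{eq:squeeze}
\dist(t^*,e)<B\ell\le BR+\dist(t_i,e)\le L/80+\dist(t_i,e)~.
\end{equation}

We claim that $\alpha\ge t_i+L/8$. Suppose not. If $\beta\le t_i$, then $\dist(t^*,e)=L/2+\dist(t_i,e)$, contrary to \eqref{eq:squeeze}. If $\beta>t_i$, then $\dist(t_i,e)<L/8$, and \eqref{eq:squeeze} gives $\ell<L/8$. So $\beta<t_i+L/4$ and $\dist(t^*,e)>L/4$, again contrary to \eqref{eq:squeeze}. This proves the claim.

If $s(t_k)\le R$, the same argument gives $\beta\le t_k-L/8$. Otherwise $k=N$, and $\beta\le t_k$ trivially. In both cases $[\alpha,\beta]\subseteq[t_i,t_k]$, so \eqref{eq:squeeze} yields
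$$\ell\le2L/B=L/(400c^3)~.$$

Let $f$ be the edge that Lemma~\ref{lem:dominant} gives for $e$. Deleting $f$ splits $T^*$ into the side of $a$ and the side of $b$. We show that $x$ is on the side of $a$.

A step of $P$ that crosses $f$ has $\dist$ at most $24c^3\ell<L/8$ from $e$. So no step before $q_i$ crosses $f$, and $q_i$ is on the side of $a$. By Lemma~\ref{lem:steps}(1), both ends of $e$ are at distance at least $L/(24c)$ from $q_i$. Both ends of $f$ are within distance $4c^2\ell+4c\ell\le6c^2\ell$ of $e$. Therefore
$$d(q_i,f)\ge\frac{L}{24c}-\frac{6L}{400c}>\frac{L}{48c}>cR\ge\rho(q_i,x)~.$$
So $[q_i,x]$ avoids $f$, and $x$ is on the side of $a$.

If $\beta\le t_k-L/8$, the symmetric argument puts $x'$ on the side of $b$. Otherwise $k=N$ and $\alpha>t_k-L/8-\ell\ge t_k-L/4$. Then $\dist(t^*,e)\ge L/4$, and \eqref{eq:squeeze} gives $\ell>L/(4B)$. Thus
$$w(f)\ge\frac{\ell}{4c}>\frac{L}{16cB}>cR\ge\rho(b,x')~,$$
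and again $x'$ is on the side of $b$.

So $f$ lies on $[x,x']$. By Lemma~\ref{lem:dominant}(3), no $\sigma_P$-fine step crosses it.
\end{proof}

Finally, a highway between two points of a cluster is thin compared with the gauge that defined the cluster.

\begin{lemma}\label{lem:thin}
Let $\sigma$ be a gauge, and suppose that $a$ and $b$ are joined by a $\sigma$-fine chain. If $m$ lies on $[a,q]$ for some point $q$ of $P$, then $\sigma_P(m)\le12c^3\theta\cdot\sigma(m)$.
\end{lemma}
\begin{proof}
Some step of $P$ crosses $m$. An end $q_k$ of this step satisfies $d(m,q_k)\le c\cdot s(t_k)$. Let $e$ attain $s(t_k)$, and let $\ell=\ell(e)$. Then $s(t_k)\le\ell$ and $\dist(t_k,e)<B\ell$. In particular, $\sigma_P(m)\le(c+1)\ell$.

Let $f$ be the edge that Lemma~\ref{lem:dominant} gives for $e$. As $f$ lies on $\Pi$, it is crossed by a $\sigma$-fine step $(x,x')$, of length $\lambda$ say. Then $\ell\le4c\cdot w(f)\le4c^2\lambda$. Going from $x$ to $m$ by way of $f$, $e$ and $q_k$, we get
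$$d(x,m)\le c\lambda+4c^2\ell+(B+1)\ell+c\ell\le c\lambda+2B\ell\le M\lambda/2~.$$
Hence $\lambda\le\theta\sigma(x)\le\theta\sigma(m)+\lambda/2$, so $\lambda\le2\theta\sigma(m)$. We conclude that
$$\sigma_P(m)\le(c+1)\cdot4c^2\lambda\le12c^3\theta\sigma(m)~.\qedhere$$
\end{proof}

\section{Clustering Analysis}
This section concerns Algorithm~\ref{alg:tree}. The first call has depth $0$.

\begin{lemma}\label{lem:depth}
In every call a suitable point $b$ exists. Every call has depth at most $H-1$.
\end{lemma}
\begin{proof}
Let $z$ be a vertex of $T^*$ such that every component of $T^*-z$ contains at most $|C|/2$ points of $C$. Let $b$ be a point of $C$ closest to $z$. Note that $z\notin C\setminus\{b\}$. Suppose that a step $(x,x')$ in $C\setminus\{b\}$ crosses $z$. Then
$$d(x,b)\le2d(x,z)\le2c\cdot d(x,x')<d(x,x')/\theta~,$$
so the step is not $d(\cdot,b)$-fine. Thus every $d(\cdot,b)$-cluster of $C\setminus\{b\}$ lies in one component of $T^*-z$, and $b$ is suitable.

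Whichever suitable $b$ is chosen, we have $\sigma'\le d(\cdot,b)$. So every $\sigma'$-cluster has at most $|C|/2$ points, and a call of depth $j$ has $1\le|C|\le n/2^j$.
\end{proof}

Lemma~\ref{lem:confine} controls a cluster with respect to one highway. We now control it with respect to all the highways above it. The losses of the different rounds essentially add up. Set
$$K_j=(2j+1)(1+1/H)^jK\qquad\text{and}\qquad\Lambda=6HK~.$$
Then $K_j\le\Lambda$ for all $j\le H-1$.

\begin{lemma}\label{lem:additive}
In a call $(C,\sigma)$ of depth $j$, all $u,v\in C$ satisfy $\rho(u,v)\le K_j\cdot\max\{\sigma(u),\sigma(v)\}$.
\end{lemma}
\begin{proof}
We use induction on $j$. In the first call, $\rho(u,v)\le c\cdot\diam(X)\le K\sigma(u)$. Assume the claim for $(C,\sigma)$, and let $u,v$ lie in a $\sigma'$-cluster of $C\setminus\{b\}$. As $\sigma'\le\sigma_P$, they are joined by a $\sigma_P$-fine chain.

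If $\sigma'$ agrees with $\sigma$ at both points, the induction hypothesis applies. If it agrees with $\sigma_P$ at both, Lemma~\ref{lem:confine} applies. So by symmetry we may assume that $\sigma'(u)=\sigma(u)$ and $\sigma'(v)=\sigma_P(v)$.

Let $m$ be the vertex of $T^*$ common to $[u,v]$, $[u,a]$ and $[v,a]$. Since $a$ minimizes $\sigma$ over $C$, the induction hypothesis gives
\begin{equation}\label{eq:first}
\rho(u,m)\le\rho(u,a)\le K_j\sigma(u)~.
\end{equation}
We claim that
\begin{equation}\label{eq:second}
\rho(m,v)\le\sigma(m)/H+K\sigma_P(v)~.
\end{equation}
Let $q$ be a point of $P$ with $d(v,q)\le\sigma_P(v)$. As $m$ lies on $[v,a]$, it lies on $[v,q]$ or on $[a,q]$. In the first case, $\rho(m,v)\le c\sigma_P(v)$. In the second case, Lemma~\ref{lem:thin} gives
$$\sigma_P(m)\le12c^3\theta\sigma(m)=\sigma(m)/(KH)~.$$
Every edge of $[m,v]\subseteq[u,v]$ is crossed by a $\sigma_P$-fine step, so \eqref{eq:second} follows from Lemma~\ref{lem:confine}.

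Finally, $\sigma(m)\le\sigma(u)+\rho(u,m)$. Adding \eqref{eq:first} and \eqref{eq:second}, we get
\begin{align*}
\rho(u,v)&\le\Big(\big(1+\tfrac1H\big)K_j+\tfrac1H\Big)\sigma(u)+K\sigma_P(v)\\
&\le\Big(\big(1+\tfrac1H\big)K_j+2K\Big)\max\{\sigma'(u),\sigma'(v)\}
\le K_{j+1}\max\{\sigma'(u),\sigma'(v)\}~.\qedhere
\end{align*}
\end{proof}

\begin{corollary}\label{cor:attach}
Let $(C',\sigma')$ be a call other than the first, and let $a'$ be the first point of its highway. For every $u\in C'$ we have $d(u,a')\le\Lambda\sigma'(u)$, and the edge that joins this highway to its parent has length at most $\Lambda\sigma'(u)$.
\end{corollary}
\begin{proof}
As $\sigma'(a')\le\sigma'(u)$, the first bound is Lemma~\ref{lem:additive}. For the second, let the parent call be $(C,\sigma)$, with highway $P$ starting at $a$. If $\sigma'(a')=\sigma_P(a')$, then some node of $P$ is within distance $\sigma'(a')$ of $a'$. Otherwise $\sigma'(a')=\sigma(a')\ge\sigma(a)$, and Lemma~\ref{lem:additive} gives $d(a',a)\le\Lambda\sigma'(a')$.
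\end{proof}

\section{Bounding the Distortion}
We begin with an observation that holds for both algorithms. Fix distinct points $u,v$. Let $(C,\sigma)$ be the deepest call whose set contains both, and let $P$ be its highway. Let $\sigma_1$ be the gauge that defines the clusters of this call, namely $\sigma'$ in Algorithm~\ref{alg:tree} and $\sigma_P$ in Algorithm~\ref{alg:line}. Either one of $u,v$ is the point $b$, where $\sigma_1$ vanishes, or the step $(u,v)$ is not $\sigma_1$-fine. In both cases
\begin{equation}\label{eq:scale}
\max\{\sigma_1(u),\sigma_1(v)\}\le R,\qquad\text{where }R=2d(u,v)/\theta~.
\end{equation}

Let $(C_1,\sigma_1),(C_2,\sigma_2),\dots$ be the deeper calls that contain $u$, in order of depth. There are none if $u=b$. The path in $Y$ from the representative of $u$ to $P$ visits these calls in reverse order. In each of them it follows the highway, and then takes the edge to the parent highway. We call this part of the path a \emph{detour}. The same description applies to $v$.

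\subsection{Trees}
\begin{lemma}\label{lem:tree}
Under assumption \eqref{eq:ref}, Algorithm~\ref{alg:tree} builds a tree with $d_Y(u,v)=O(c^{16}\log^3n)\cdot d(u,v)$.
\end{lemma}
\begin{proof}
Gauges only decrease along the recursion, so $\sigma_j(u)\le R$ for all $j$. By Corollary~\ref{cor:attach}, the first node of the highway of $C_j$ is within distance $\Lambda R$ of $u$. Its edge to the parent has length at most $\Lambda R$, and so ends within distance $2\Lambda R$ of $u$.

On each highway, the path therefore connects two nodes at distance at most $3\Lambda R$. By Lemma~\ref{lem:steps}(1), each detour has length at most $9c\Lambda R+\Lambda R\le10c\Lambda R$. By Lemma~\ref{lem:depth}, each of $u,v$ has at most $H-1$ detours.

The two paths reach $P$ at nodes whose distance is at most $4\Lambda R+d(u,v)\le5\Lambda R$. The part of $P$ between these nodes has length at most $15c\Lambda R$. Altogether,
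$$d_Y(u,v)\le20cH\Lambda R=O(c^4K^2H^3)\cdot d(u,v)~,$$
and $K=O(c^6)$.
\end{proof}

One of the values of $c$ that we try satisfies \eqref{eq:ref} and is at most $16\ct$. So Lemma~\ref{lem:tree} proves Theorem~\ref{thm:tree}.

\subsection{The Line}
\begin{lemma}\label{lem:line}
If $T^*$ in \eqref{eq:ref} is a path, then Algorithm~\ref{alg:line} completes, and it builds a tree with $d_Y(u,v)=O(c^{12})\cdot d(u,v)$.
\end{lemma}
\begin{proof}
Consider any call, and let $a$ and $b$ be the first and last points of its set along $T^*$. Every point $x$ of the set lies on $[a,b]$. By Lemma~\ref{lem:thin}, the highway from $a$ to $b$ has gauge at most $12c^3\theta\sigma(x)\le\sigma(x)/2$ at $x$, where $\sigma$ is the gauge of the call. So a suitable pair always exists.

Whichever suitable pairs are chosen, \eqref{eq:scale} gives $\sigma_j(u)\le R_j$, where $R_j=2^{1-j}R$. Let $y_j$ minimize $\sigma_j$ over $C_j$. Now $\sigma_j$ is the gauge of the parent highway, and $C_j$ is one of its clusters. So Lemma~\ref{lem:confine} gives $d(u,y_j)\le KR_j$.

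Both ends of the edge from the highway of $C_j$ to its parent are within distance $\sigma_j(y_j)\le R_j$ of $y_j$. Hence this edge has length at most $2R_j$, and both its ends are within distance $2KR_j$ of $u$. On the highway of $C_j$, the path therefore connects two nodes at distance at most $4KR_j$. By Lemma~\ref{lem:steps}(1), the detour in $C_j$ has length at most $12cKR_j+2R_j\le13cKR_j$.

The detours of $u$ thus sum to at most $26cKR$, and so do those of $v$. The two paths reach $P$ at nodes whose distance is at most $4KR+d(u,v)\le5KR$. Hence
$$d_Y(u,v)\le52cKR+15cKR=O(cKM)\cdot d(u,v)=O(c^{12})\cdot d(u,v)~.\qedhere$$
\end{proof}

One of the values of $c$ that we try lies between $\cl$ and $2\cl$. So the spanning tree $T$ that we keep has dilation $D=O(\cl^{12})$. The optimal embedding of $(X,d)$ into the line embeds $(X,d_T)$ with distortion at most $\cl D$. Fact~\ref{fact:bcis} therefore finds an embedding of $(X,d_T)$ with distortion $O((\cl D)^{\gamma_0})$. As an embedding of $(X,d)$, its distortion is larger by a factor of at most $D$. This proves Theorem~\ref{thm:line}, with $\gamma=13\gamma_0+12$.

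\begin{corollary}\label{cor:approx}
In general metric spaces, minimum distortion embedding into trees and minimum dilation spanning tree can be approximated in polynomial time within $O(n^{15/16}\log^{3/16}n)$. Minimum distortion embedding into the line can be approximated within $O(n^{1-1/\gamma})$.
\end{corollary}
\begin{proof}
Return the better of our solution and the solution of distortion $O(n)$ mentioned in the preliminaries. Every spanning tree has dilation at least $\ct$. So the first two ratios are $O(\min\{n/\ct,\ \ct^{15}\log^3n\})$, and the third is $O(\min\{n/\cl,\ \cl^{\gamma-1}\})$.
\end{proof}

\appendix
\section{Index}\label{app:index}
\begin{multicols}{2}
\footnotesize
\subsubsection*{Preliminaries}
\begin{description}
\item[$T^*,w,\rho$]: reference tree on $X$, its edge lengths and its metric.
\item[{$[x,y]$}]: path in $T^*$.
\item[Gauge]: nonnegative $1$-Lipschitz function on $X$.
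\item[$\sigma$-fine step]: step of length at most $\theta$ times the gauge at each of its ends.
\item[$\sigma$-cluster]: component under $\sigma$-fine steps.
\end{description}
\subsubsection*{Constants}
\begin{description}
\item[$c$]: at least $2$, with $d\le\rho\le c\cdot d$.
\item[$B,M,K$]: $800c^3$, $20c^2B$ and $2cM$.
\item[$H,\Lambda$]: $\lfloor\log_2n\rfloor+1$ and $6HK$.
\item[$\theta$]: $1/(12c^3KH)$ for trees, $1/M$ for the line.
\end{description}
\subsubsection*{Notations}
\begin{description}
\item[$\Pi$]: the path $[a,b]$.
\item[$r(x)$]: gap at $x$, for the pair $a,b$.
\item[$W$]: points with a positive gap.
\item[$P$]: highway $(q_0,\dots,q_N)$ from $a$ to $b$.
\item[$t_i$]: position of $q_i$ along $P$.
\item[$\ell(e)$]: length of the step $e$ of $P$.
\item[$\dist$]: distance between positions and intervals of $P$.
\item[$s(t)$]: thickness at position $t$.
\item[Dominant step]: step attaining $s(t)$ for some $t$.
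\item[$\sigma_P$]: gauge of $P$.
\item[$Y$]: tree built from the highways.
\end{description}
\end{multicols}
\end{document}
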